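\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\fL}{\mathfrak L}
\newcommand{\s}{\mathfrak s}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\vep}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Cc}{C_c^\infty}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1.}}

\title{\bf Well-posedness of the martingale problem for the two-dimensional stochastic heat equation at criticality}
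\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the semimartingale characteristics found by Y.-T.~Chen for the two-dimensional stochastic heat equation at criticality determine its law. Existence and uniqueness hold for all initial data in weighted $H^{-1}$, among solutions whose quadratic variation has a logarithmic modulus of continuity. No sign, moment or independence assumption is made. For bounded data we also show that the covariation measure is a function of the current state, given at all positive times by a two-term expansion of the mollified square.
\end{abstract}

\tableofcontents

\section{Introduction}
The critical two-dimensional stochastic heat flow (SHF) was constructed by Caravenna, Sun and Zygouras \cite{CSZ}. Tsai \cite{T} characterized it as a flow with independent increments and four prescribed moments. Its description as a semimartingale is due to Chen \cite{C} and Nakashima \cite{N}. We show that Chen's description determines the law, and we put it in a local form.

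The formal equation is $\partial_tX=\frac12\Delta X+\Lambda^{1/2}X\xi$ on $\R^2$, with $\xi$ a space-time white noise. Under the critical renormalization of Bertini and Cancrini \cite{BC}, the limit depends on a parameter $\beta>0$ and satisfies
\begin{equation}\label{eq:she}
\mathrm dX=\tfrac12\Delta X\dd t+\mathrm dM,
\end{equation}
where $M$ is an orthogonal martingale measure. The formal value $\Lambda X^2\dd x\dd t$ of its covariation measure has no meaning, because $X_t$ is a singular measure. Two substitutes are known. With $P_\vep$ the heat semigroup, Nakashima \cite[Theorem 1.3]{N} proved that
\begin{equation}\label{eq:nak}
\la M,M\ra(\mathrm dx,\mathrm dt)=\lim_{\vep\to0}\frac{4\pi}{\log\vep^{-1}}(P_\vep X_t(x))^2\dd x\dd t.
\end{equation}
This holds for every $\beta$, and also for the deterministic heat flow, so it cannot characterize $X$. Chen's main theorem \cite[Theorem 2.11]{C} is an exact formula that does involve $\beta$. It expresses $\la M,M\ra$ as a deterministic term plus a stochastic integral against $X\otimes M$.

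Chen asks whether this formula determines the law of $X$ \cite[Section 1.1]{C}. Nakashima asks whether \eqref{eq:nak} becomes well posed when more information is imposed \cite[Remark 1.4]{N}. Uniqueness is still listed as open in \cite{DHP}.

\subsection{Overview of main results}
Let $\gamma$ be the Euler--Mascheroni constant, and put
\[
\ell_\vep=\frac1{4\pi}\Big(\log\frac1{\beta\vep}-\gamma\Big).
\]
The information missing from \eqref{eq:nak} is one more term of the expansion:
\begin{equation}\label{eq:bp}
(P_\vep X_t(x))^2\dd x\dd t-\ell_\vep\la M,M\ra(\mathrm dx,\mathrm dt)\longrightarrow0.
\end{equation}
We call a solution of \eqref{eq:she} \emph{regular} if, away from time zero, its quadratic variation has modulus of continuity $O(\log^{-K}(1/h))$. Here $K$ is an absolute constant. The process constructed in \cite{C} is regular.

Theorem~\ref{thm:main} shows that, for a regular solution, each of the following holds if and only if $X$ is the SHF: Chen's formula; the local relation \eqref{eq:bp}; the formulas for the first two conditional moments. It also extends Chen's formula from bounded initial data to weighted $H^{-1}$, which is locally the largest class in which the formula makes sense. Two consequences are a characterization of L\'evy type and the martingale representation property.

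Theorem~\ref{thm:fixed} removes the time integration from \eqref{eq:bp} for bounded data. Almost surely $\la M,M\ra=\nu_t(\mathrm dx)\dd t$, and $(P_\vep X_t)^2=\ell_\vep\nu_t+O(\vep^{1/2-})$ at all positive times. Thus $\nu_t$ is a function of $X_t$ alone, and $\beta$ can be read from one time slice.

Theorem~\ref{thm:counter} shows that regularity cannot be dropped from Theorem~\ref{thm:main}: there is a continuous solution with the correct first two conditional moments that is not the SHF. This example violates Chen's formula. We do not know whether that formula implies uniqueness for solutions that are merely continuous.

\subsection{Context and literature review}
The closest uniqueness theorem is Tsai's \cite[Theorem 1.3]{T}. It concerns two-parameter flows with independent increments, and it assumes four moments. Tsai remarks that two moments and a bound on a higher one should suffice in that setting \cite[Remark 1.4]{T}. A solution of the martingale problem comes with no flow, no independence and no moment bound.

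Our main step is to produce the moment bounds. Chen's formula bounds the expected quadratic variation over a time $h$ by the $H^{-1}$ energy below scale $\sqrt h$, with a factor $1/\log(1/h)$. Martingale inequalities bound that energy by the quadratic variation. Together the two estimates improve a logarithmic modulus to a power bound. We then use Lindeberg's replacement method, which was brought to this subject in \cite{CSZ,T}.

The expansion of $(P_\vep X)^2$ by It\^o's formula and the operator $\fL$ of Section~\ref{sec:ito} come from \cite{C}; see also \cite{N}. Relation \eqref{eq:bp} is a pathwise analogue of the Bethe--Peierls boundary condition for a point interaction \cite{AGHH}, which governs the moments \cite{BC,GQT}. For existence we use the flow of \cite{T} and one fourth-moment bound from \cite{C}. Chen's formula itself is derived again. A time density for $\la M,M\ra$ already appears in \cite[Theorem 2.11]{C}, as a functional of the past. Strict positivity, used only in Theorem~\ref{thm:fixed} (3$^\circ$), is due to Clark and Tsai \cite{CT}.

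\medskip\noindent{\bf Frequently used notation.}
The kernel of $P_t$ is $p_t(x)=(2\pi t)^{-1}e^{-|x|^2/2t}$. We write $\la f,g\ra=\int_{\R^2}fg\dd x$, $f_t=f(\cdot,t)$, $\la x\ra=(1+|x|^2)^{1/2}$ and $\|\cdot\|_p$ for the norm of $L^p(\PP)$. Constants $C$ may depend on $\beta$, the weight, the time horizon and the exponents in use. A constant $C_p$ depends on $p$ only.

\section{Statement of main theorems}
\subsection{State spaces and solutions}
A \emph{weight} is a smooth function $w>0$ with $|\nabla^jw|\le C(j)w$ for all $j\ge1$. Examples are $\la x\ra^c$ and $e^{c\la x\ra}$ for $c\in\R$. Fix a weight. For $0\le\theta<1$ set
\[
e_u(\mu)=\la w,(P_u\mu)^2\ra,\qquad |\mu|_\theta^2=\int_0^1u^{-\theta}e_u(\mu)\dd u.
\]
The completion $\cH^\theta$ of $\Cc(\R^2)$ in this norm is the Sobolev space $H^{\theta-1}$ with weight $w$. Our state space is $\cH=\cH^0$. If $w$ is integrable, every $\cH^\theta$ contains the bounded functions.

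\begin{defi}
Let $M$ be a continuous orthogonal local martingale measure \cite{W} for a filtration $(\F_t)$, with covariation measure $A=\la M,M\ra$. Write $A(f)=\int f\dd A$, and assume that $a(I):=A(w\one_{\R^2\times I})$ is finite a.s.\ for bounded intervals $I$. A \emph{solution} started from $X_0\in\cH$ is a process of the form
\begin{equation}\label{eq:mild}
X_t(\phi)=X_0(P_t\phi)+\int_0^t\!\!\int P_{t-r}\phi\dd M,\qquad\phi\in\Cc(\R^2).
\end{equation}
It is \emph{regular} if, almost surely, for all $0<s<T$,
\begin{equation}\label{eq:reg}
\sup\{a(I):I\subset[s,T],\ |I|\le h\}=O(\log^{-K}(1/h))\quad\text{as }h\to0.
\end{equation}
The absolute constant $K\ge5$ is fixed in the proof of Proposition~\ref{prop:improve}.
\end{defi}

As usual, \eqref{eq:mild} implies $M_t(\phi)=X_t(\phi)-X_0(\phi)-\frac12\int_0^tX_r(\Delta\phi)\dd r$. So $M$ and $A$ are functions of $X$.

The two-body delta-Bose gas enters through
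\begin{gather*}
\s(t)=\int_0^\infty\frac{4\pi\beta^ut^{u-1}}{\Gamma(u)}\dd u,\qquad
\cK_t\mu=\int_0^t\s(t-u)P_{(t-u)/2}\big[(P_u\mu)^2\big]\dd u,\\
q_t(\mu,\phi)=\mu(P_t\phi)^2+\int_0^t\la(P_{t-r}\phi)^2,\cK_r\mu\ra\dd r.
\end{gather*}
The form $q_t$ is symmetric in its two arguments. Let $\cT$ be the class of smooth $f$ on $\R^2\times[0,\infty)$ that vanish for large $t$ and have all derivatives $O(w)$. Define
\begin{gather*}
(Rf)_t=\int_0^\infty\s(u)P_{u/2}f_{t+u}\dd u,\\
\cE_t(f)=\int_0^\infty\la f_{t+u},(P_uX_t)^2\ra\dd u,\qquad
\Phi_t(f)=\int_0^\infty P_u(f_{t+u}P_uX_t)\dd u.
\end{gather*}
For a regular solution these integrals converge absolutely when $t>0$ (Lemma~\ref{lem:path}). Note that $\cE_t(Rg)=\int_t^\infty\la g_r,\cK_{r-t}X_t\ra\dd r$.

\subsection{Well-posedness}
Let $Z$ be the SHF with parameter $\log\beta$ in the normalization of \cite{T}. For $\mu\in\Cc$ put
\[
X^\mu_t(\phi)=Z_{0,t}(\mu,\phi):=\iint\mu(x)\phi(y)Z_{0,t}(\mathrm dx,\mathrm dy).
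\]
Proposition~\ref{prop:exist} extends $\mu\mapsto X^\mu$ to $\cH$ by continuity.

\begin{thm}\label{thm:main}
Let $\mu\in\cH$. Then $X^\mu$ is a regular solution. For any regular solution $X$ started from $\mu$, the following are equivalent.
\begin{itemize}
\item[\rm(a)] For every $g\in\cT$, the integral $\int\Phi(Rg)^2\dd A$ is finite a.s., and
\begin{equation}\label{eq:chen}
A(g)=\int_0^\infty\la g_t,\cK_t\mu\ra\dd t+2\int_0^\infty\!\!\int\Phi_r(Rg)\dd M.
\end{equation}
\item[\rm(b)] $|X_t-\mu|_0\to0$ in probability as $t\to0$, and for every $f\in\Cc(\R^2\times(0,\infty))$,
\[
\int_0^\infty\la f_t,(P_\vep X_t)^2\ra\dd t-\ell_\vep A(f)\longrightarrow0\quad\text{in probability as }\vep\to0.
\]
\item[\rm(c)] For all $0\le s\le t$ and $\phi\in\Cc(\R^2)$,
\[
\E[X_t(\phi)\mid\F_s]=X_s(P_{t-s}\phi),\qquad\E[X_t(\phi)^2\mid\F_s]=q_{t-s}(X_s,\phi).
\]
\item[\rm(d)] $X$ has the law of $X^\mu$.
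\end{itemize}
In that case $X$ is Markov, and \eqref{eq:chen} holds for every Borel $g$ with $|g|\le Cw\one_{[0,T]}$.
\end{thm}

Equation \eqref{eq:chen} is the first formula of \cite[Theorem 2.11]{C}, with the kernel there written through $R$.

\begin{rmk}
(1$^\circ$) If $\mu\notin H^{-1}_{\rm loc}$, the first term on the right of \eqref{eq:chen} is infinite for every nonzero $g\ge0$ in $\cT$. Indeed, $Rg$ is then positive for small times. So the local regularity of $\mu$ cannot be lowered.

(2$^\circ$) A solution is regular as soon as $a$ has a density in $L^{1+\delta}_{\rm loc}(0,\infty)$ for some $\delta>0$. This is the case if the second formula of \cite[Theorem 2.11]{C} holds with its inner stochastic integral square-integrable on $\Omega\times[0,T]$, as it is in \cite[Section 5.2]{C}. It is also regular if it obeys the moment bound \eqref{eq:four} from \cite{C} and $w$ is integrable. Hence Chen's problem is well posed in the integrability class used in \cite{C}.
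\end{rmk}

\begin{cor}\label{cor:levy}
{\rm(1$^\circ$)} Let $\mu\in\cH$ for a polynomial weight. Let $X$ be a continuous adapted process of tempered distributions with $X_0=\mu$. Suppose that for every Schwartz function $\phi$, the identities in {\rm(c)} hold and $t\mapsto X_t(\phi)$ is locally H\"older on $(0,\infty)$. Then $X$ has the law of $X^\mu$.

{\rm(2$^\circ$)} In the augmented natural filtration of $X^\mu$, every square-integrable martingale is a constant plus a stochastic integral with respect to $M$.
\end{cor}

\subsection{Fixed times and the role of regularity}
\begin{thm}\label{thm:fixed}
Let $\mu$ be a bounded function and $X=X^\mu$. There is a vaguely continuous process $(\nu_t)_{t>0}$ of Radon measures with $A(\mathrm dx,\mathrm dt)=\nu_t(\mathrm dx)\dd t$. For all $\phi\in\Cc$, $0<s<T$, $\kappa<1/2$ and $p<\infty$, it has the following properties.

{\rm(1$^\circ$)} $\sup_{0<t\le T}\|\nu_t(\phi)\|_p<\infty$, and $t\mapsto\nu_t(\phi)$ is a.s.\ $\kappa$-H\"older on $[s,T]$.

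{\rm(2$^\circ$)} Almost surely and in $L^p$,
\[
\sup_{s\le t\le T}\big|\la\phi,(P_\vep X_t)^2\ra-\ell_\vep\nu_t(\phi)\big|=O(\vep^\kappa).
\]

{\rm(3$^\circ$)} Suppose that $\mu\ge0$ is not a.e.\ zero. For fixed $t>0$ and a nonempty open set $D$, the laws of $X_t|_D$ for distinct values of $\beta$ are mutually singular.
\end{thm}

Part (1$^\circ$) gives $\|A(\phi\one_I)\|_p\le C|I|$ for every $p$. The bound in \cite[Theorem 2.7]{C} gives $C|I|^{1-\delta}$ for $p=2$.

\begin{thm}\label{thm:counter}
For every nonzero $\mu\in\Cc$ there is a signed solution that satisfies {\rm(c)} and equals $P_t\mu$ until an exponentially distributed time. It does not have the law of $X^\mu$.
\end{thm}

\noindent{\bf Organization of the proofs.}
Section~\ref{sec:ito} expands the mollified square of any regular solution. Section~\ref{sec:mom} proves the moment bounds and the equivalence of (a), (b) and (c). Section~\ref{sec:law} completes Theorem~\ref{thm:main} and proves Corollary~\ref{cor:levy}. Sections~\ref{sec:fixed} and~\ref{sec:counter} prove Theorems~\ref{thm:fixed} and~\ref{thm:counter}. The deterministic bounds used throughout are in Section~\ref{sec:heat}.

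\section{Expansions of mollified squares}\label{sec:ito}
For any solution and $v>0$, the process $t\mapsto P_{v-t}X_t$, $t<v$, is a continuous local martingale in $L^2(w\dd x)$. We choose the version for which $(u,t)\mapsto P_uX_t$ is continuous in this space for $u>0$. Since $p_u^2=p_{u/2}/(4\pi u)$, It\^o's formula gives, for $s\le t<v$ and $|\psi|\le Cw$,
\begin{align}\label{eq:ito}
\la\psi,(P_{v-t}X_t)^2\ra={}&\la\psi,(P_{v-s}X_s)^2\ra+2\int_s^t\!\!\int P_{v-r}(\psi P_{v-r}X_r)\dd M\notag\\
&+\int_s^t\!\!\int\frac{P_{(v-r)/2}\psi}{4\pi(v-r)}\dd A.
\end{align}
For $\psi=w$, the last term is the scalar bracket of the martingale.

\subsection{The energy at small scales}
Let $p\ge2$ and $\sigma=1-1/p$. Let $\tau=2^{-n_0}\le u_w/4$, with $u_w$ from Lemma~\ref{lem:heat}. For $n\ge n_0$, let $\cP_n$ be the partition of $[0,\tau]$ into intervals of length $2^{-n}$. Put
\[
b_n=\Big(\sum_{I\in\cP_n}\|a(I)\|_p^p\Big)^{1/p},\qquad
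c_n=2^{-n}\Big(\sum_{I\in\cP_n}\big\|\sup_{t\in I}e_{2^{1-n}}(X_t)\big\|_p^p\Big)^{1/p}.
\]

\begin{lem}\label{lem:dyadic}
Let $1/p<\alpha<1$. If $\|e_u(X_0)\|_p\le\rho u^{-\alpha}$ for $0<u\le1$, then
\[
c_n\le C\rho\,2^{-n(1-\alpha)}+C_p\sum_{l=n_0}^n2^{-\sigma(n-l)}b_l.
\]
\end{lem}
\begin{proof}
Let $u=2^{-n}$ and let $I\in\cP_n$ have right endpoint $t_I$. Put $v=t_I+u$. For $t\in I$ we have $e_{2u}(X_t)\le2e_{v-t}(X_t)$. The Burkholder--Davis--Gundy (BDG) inequality in $L^2(w\dd x)$ therefore gives
\[
u\,\big\|\sup_{t\in I}e_{2u}(X_t)\big\|_p\le4u\|e_v(X_0)\|_p+C_p\Big\|\int_0^{t_I}\frac{u\,a(\mathrm dr)}{v-r}\Big\|_p.
\]
As $I$ varies, $v$ runs over multiples of $u$. Since $\alpha p>1$, the first term has $\ell^p$ norm at most $C\rho u^{1-\alpha}$. The integral is at most
\[
2\sum_{l=n_0}^n2^{l-n}a\big([t_I-2^{-l},t_I]\cap[0,\tau]\big).
\]
The $l$th interval is covered by two members of $\cP_l$, and each member is used by at most $3\cdot2^{n-l}$ intervals $I$. So the $l$th term has $\ell^p$ norm at most $C_p2^{l-n}2^{(n-l)/p}b_l$.
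\end{proof}

We use the following stopping argument twice. Suppose that \eqref{eq:reg} holds on $[0,\tau]$ with some exponent $K'$. Stop $M$ at the infimum of those $t$ for which $a(I)>N\log^{-K'}(e/|I|)$ for some $I\subset[0,t]$. This time is at least $\tau$ for large $N$. The solution driven by the stopped measure agrees with $X$ up to that time. It satisfies $a(I)\le N\log^{-K'}(e/|I|)$ for all $I\subset[0,\tau]$. Since $\sum_Ia(I)^p\le a([0,\tau])\max_Ia(I)^{p-1}$, it obeys
\begin{equation}\label{eq:apriori}
b_n\le CNn^{-K'\sigma}.
\end{equation}

\begin{lem}\label{lem:path}
For a regular solution and $0<s<T$, put $\bar e_u=\sup_{s\le t\le T}e_u(X_t)$. Then $\int_0^1u^{-1/2}\bar e_u^{1/2}\dd u<\infty$ a.s. In particular, $X$ is continuous in $\cH$ on $(0,\infty)$.
\end{lem}
\begin{proof}
We may assume that $[s,T]\subset(s',s'+\tau]$ for some $s'>0$. Write $X_t=P_{t-s'}X_{s'}+X'_t$. The energy $e_u$ of the first term is bounded uniformly in $u\le1$ and $t\in[s,T]$. The second term is a solution started from zero at time $s'$.

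After stopping, \eqref{eq:apriori} and Lemma~\ref{lem:dyadic} with $p=2$ give $c_n\le CNn^{-K/2}$ for $X'$. Hence $\sum_nc_n^{1/2}<\infty$, which gives the integral bound. The bound implies $\int_0^1\bar e_u\dd u<\infty$, and continuity follows by dominated convergence.
\end{proof}

\subsection{The limit of the renormalized square}
For $f\in\cT$ and $t<T$, let
\[
(\fL_Tf)_t=\ell_{T-t}f_t-\int_0^{T-t}\frac{P_{u/2}f_{t+u}-f_t}{4\pi u}\dd u.
\]
This is the operator of \cite[Theorem 2.10]{C}. It is independent of $T$ once $T$ is beyond the support of $f$, and we then write $\fL f$. By Lemma~\ref{lem:heat}, $\fL$ and $R$ are mutually inverse on $\cT$.

\begin{prop}\label{prop:B}
Let $X$ be regular, $f\in\cT$ and $f^T=f\one_{[0,T]}$. As $\vep\to0$,
\[
B^\vep_{s,T}(f):=\int_s^T\la f_t,(P_\vep X_t)^2\ra\dd t-\ell_\vep A(f\one_{(s,T]})
\]
converges in probability, locally uniformly in $s\in(0,T]$, to
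\begin{equation}\label{eq:B}
B_{s,T}(f)=\cE_s(f^T)+2\int_s^T\!\!\int\Phi_r(f^T)\dd M-A(\one_{(s,T]}\fL_Tf).
\end{equation}
If $f$ vanishes near $t=0$, the same holds for $s=0$.
\end{prop}
\begin{proof}
Apply \eqref{eq:ito} with $v=t+\vep$ and $\psi=f_t$, and integrate over $t\in[s,T]$. For fixed $\vep$, the stochastic Fubini theorem applies after localization. We obtain
\[
B^\vep_{s,T}(f)=\int_0^{T-s}\la f_{s+u},(P_{u+\vep}X_s)^2\ra\dd u+2\int_s^T\!\!\int\Phi^\vep_r\dd M-A(\one_{(s,T]}g^\vep),
\]
where
\[
\Phi^\vep_r=\int_0^{T-r}P_{u+\vep}(f_{r+u}P_{u+\vep}X_r)\dd u,\qquad
g^\vep_r=\ell_{T-r+\vep}f_r-\int_0^{T-r}\frac{P_{(u+\vep)/2}f_{r+u}-f_r}{4\pi(u+\vep)}\dd u.
\]
The first term converges locally uniformly, because $P_\vep$ tends to the identity uniformly on compact subsets of $\cH$.

By Lemma~\ref{lem:heat}, the integrand of $\Phi^\vep_r$ is at most $Cw^{1/2}u^{-1/2}\bar e_u^{1/2}$. Lemma~\ref{lem:path} and dominated convergence give $\int_s^T\!\int(\Phi^\vep-\Phi(f^T))^2\dd A\to0$ a.s. So the stochastic integrals converge.

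Finally, $g^\vep\to\fL_Tf$ pointwise, and $|g^\vep_r|\le Cw(1+|\log(T-r)|)$. This bound is $A$-integrable by \eqref{eq:reg}.

If $f=0$ for $t\le2s_0$, then for $r\le s_0$ all the integrals above involve only $u\ge s_0$. No singularity arises on $[0,s_0]$, which gives the last claim.
\end{proof}

By its definition as a limit, $B$ is additive over adjacent time intervals. We write $B_{s,\infty}(f)$ when $T$ is beyond the support of $f$.

\section{Moments and their applications}\label{sec:mom}
The estimates of this section rest on the inequality
\begin{equation}\label{eq:pot}
\E[A(g\one_{(s,\infty)})\mid\F_s]\le\cE_s(Rg),\qquad g\ge0.
\end{equation}
Both sides are measures in $g$. So the inequality, or the corresponding equality, extends from $g\in\Cc$ to all Borel $g\ge0$.

\subsection{Second moments}
\begin{lem}\label{lem:second}
If a solution started from $\mu\in\cH$ satisfies \eqref{eq:pot} for $s=0$, then for $0<t\le T$ and $\theta<1$,
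\[
\E a([0,T])\le C|\mu|_0^2,\qquad\E|X_t-P_t\mu|_0^2\le C\int_0^te_u(\mu)\dd u,\qquad\E|X_t|_\theta^2\le C(t)|\mu|_0^2.
\]
\end{lem}
\begin{proof}
Put $k(r)=\int_0^r\s(r-u)e_u(\mu)\dd u$. Then $\E a(\mathrm dr)\le Ck(r)\dd r$, which gives the first bound. It\^o's isometry gives
\[
\E e_u(X_t-P_t\mu)\le C\int_0^t\frac{k(r)}{u+t-r}\dd r.
\]
Integrating in $u$ and using Lemma~\ref{lem:heat} (3$^\circ$) proves the second bound. On $[t/2,t]$ we have $k\le C(t)|\mu|_0^2$. Hence $\E e_u(X_t)\le C(t)|\mu|_0^2\log(2/u)$, and the third bound follows.
\end{proof}

\begin{lem}\label{lem:two}
Let $X$ be adapted, with $X_0=\mu$ and $X_t\in\cH$ a.s.\ for each $t$. Suppose that {\rm(c)} holds and that $t\mapsto X_t(\phi)$ is continuous for each $\phi\in\Cc$. Then $X$ is a solution, and \eqref{eq:pot} holds with equality for all $s\ge0$.
\end{lem}
\begin{proof}
By approximation, (c) with $s=0$ extends to smooth $\phi$ whose derivatives have Gaussian decay. Taking $\phi=p_u(x-\cdot)$ and computing as in Lemma~\ref{lem:second} gives $\sup_{t\le T}\E|X_t|_0^2<\infty$. So the extension holds for every $s$. The same computation gives $\E|X_t-X_s|_0^2\to0$ as $t\downarrow s$. Thus (c) survives the usual augmentation of the filtration.

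The process $M_t(\phi)=X_t(\phi)-\mu(\phi)-\frac12\int_0^tX_r(\Delta\phi)\dd r$ is a continuous $L^2$ martingale. Divide $[s,t]$ by points $t_j$ with spacing $h$, and put $D_j=X_{t_{j+1}}(\phi)-X_{t_j}(P_h\phi)$. The $D_j$ are martingale differences, and
\begin{align*}
\E[D_j^2\mid\F_s]&=q_{t_{j+1}-s}(X_s,\phi)-q_{t_j-s}(X_s,P_h\phi)\\
&=\int_{t_j}^{t_{j+1}}\la(P_{t_{j+1}-r}\phi)^2,\cK_{r-s}X_s\ra\dd r.
\end{align*}
The errors $M_{t_{j+1}}(\phi)-M_{t_j}(\phi)-D_j$ are martingale differences of size $O(h)$ in $L^2$. Letting $h\to0$ gives
\begin{equation}\label{eq:var}
\E[(M_t(\phi)-M_s(\phi))^2\mid\F_s]=\int_s^t\la\phi^2,\cK_{r-s}X_s\ra\dd r.
\end{equation}

Suppose that $\sum_i\phi_i\psi_i=0$. By polarization, $\sum_i\la M(\phi_i),M(\psi_i)\ra$ is a continuous martingale of finite variation, so it vanishes. Hence $f\mapsto\la M(f),M(\chi)\ra$ is a well-defined linear map, where $\chi\in\Cc$ equals one on the support of $f$. It sends $\phi^2$ to $\la M(\phi)\ra$. It sends $f\ge0$ to an increasing process, since $f+\eta\chi^2=(\chi\sqrt{f+\eta})^2$ for every $\eta>0$.

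Riesz's theorem, applied on a countable dense family, now gives a random measure $A$ with $\la M(\phi)\ra_t=A(\phi^2\one_{[0,t]})$. So $M$ extends to an orthogonal martingale measure, and \eqref{eq:var} is equality in \eqref{eq:pot}. The same telescoping sum, with $P_{t-t_{j+1}}\phi$ in place of $\phi$ in $D_j$, gives \eqref{eq:mild}.
\end{proof}

\subsection{From a logarithmic modulus to power bounds}
We use Garsia's lemma \cite[VI.99]{DM} in the following form. Let $a$ be a continuous adapted increasing process on $[t_0,t_1]$. If $\E[a_{t_1}-a_t\mid\F_t]\le\E[\xi\mid\F_t]$ for all $t$, then $\|a_{t_1}-a_{t_0}\|_p\le p\|\xi\|_p$.

\begin{prop}\label{prop:improve}
Let $p\ge2$ and $1/p<\alpha<1$. Consider a solution that satisfies \eqref{eq:pot} for all $s\ge0$, and \eqref{eq:reg} on $[0,T]$. Suppose that $\|e_u(X_0)\|_p\le\rho u^{-\alpha}$ for $0<u\le1$. Then, for $I\subset[0,T]$, $u\le1$, $t+h\le T$ and $0<\theta<1-\alpha$,
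\begin{gather}
\|a(I)\|_p\le C\rho|I|^{1-\alpha},\qquad\big\|\sup_{t\le T}e_u(X_t)\big\|_p\le C\rho u^{-\alpha},\label{eq:mom1}\\
\big\|\,|X_{t+h}-P_hX_t|_\theta^2\big\|_p\le C\rho h^{1-\alpha-\theta}.\label{eq:mom2}
\end{gather}
\end{prop}
\begin{proof}
We stop $M$ at $T$ and work first on $[0,\tau]$, where $\tau=2^{-n_0}$ is chosen below.

\step1 Let $I\in\cP_n$ have right endpoint $t_I$, and let $t\in I$. Apply \eqref{eq:pot} with $g=w\one_{[0,t_I]}$. By Lemma~\ref{lem:heat}, if $n_0$ is large in terms of $w$ and $\beta$,
\[
\E[a((t,t_I])\mid\F_t]\le\frac{200}{n}\int_0^{2^{-n}}e_u(X_t)\dd u\le\frac{800}n\sum_{m\ge n}2^{-m}e_{2^{1-m}}(X_t).
\]
Take the supremum over $t\in I$ in each term on the right. Garsia's lemma and Minkowski's inequality give $b_n\le800p\,n^{-1}\sum_{m\ge n}c_m$. By Lemma~\ref{lem:dyadic},
\begin{equation}\label{eq:loop}
b_n\le C\rho\,2^{-n(1-\alpha)}+(Qb)_n,\qquad(Qb)_n=\frac{C_p}n\sum_{l\ge n_0}2^{-\sigma(n-l)^+}b_l.
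\end{equation}

\step2 Put $k=k_p=1+4C_p$, with $C_p$ from \eqref{eq:loop}. For the sequence $y_n=n^{-k}$,
\[
(Qy)_n\le C_p\Big(\frac1{k-1}+\frac Cn\Big)y_n.
\]
Here we used $l^{-k}\le n^{-k}(1+n-l)^k$ for $l<n$. For the sequence $z_n=2^{-n(1-\alpha)}$ we have $(Qz)_n\le Cz_n/n$, since $1-\alpha<\sigma$. Choose $n_0$ so large that $Qy\le y/2$ and $Qz\le z/2$. This choice depends only on $p$, $\alpha$, $w$ and $\beta$.

\step3 Suppose that \eqref{eq:reg} holds with the exponent $K'=k_p/\sigma$. Stop $M$ as in Section~\ref{sec:ito}. The stopped solution still satisfies \eqref{eq:pot}. Indeed, after the stopping time its left side vanishes, and before that time its right side is unchanged. By \eqref{eq:apriori}, $b\le CNy$. Iterating \eqref{eq:loop} $j$ times gives
\[
b\le2C\rho z+2^{-j}CNy.
\]
Let $j\to\infty$ and then $N\to\infty$. We get $b_n\le C\rho z_n$, and Lemma~\ref{lem:dyadic} gives $c_n\le C\rho z_n$. This proves \eqref{eq:mom1} on $[0,\tau]$. In particular $X_\tau$ satisfies the hypothesis with $C\rho$ in place of $\rho$, so finitely many repetitions cover $[0,T]$.

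\step4 Define $K=\max(5,2k_2)$. Then Step 3 applies for $p=2$. For $p>2$, first use the case $p=2$ with the exponent $\max(\alpha,3/4)$. The geometric decay of $b_n$ and the Borel--Cantelli lemma show that $a$ is a.s.\ H\"older on $[0,T]$. So \eqref{eq:reg} holds with every exponent, and Step 3 applies for $p$.

Finally, BDG in $\cH^\theta$ and Lemma~\ref{lem:heat} (2$^\circ$) bound the left side of \eqref{eq:mom2} by
\[
C\Big\|\int_t^{t+h}(t+h-r)^{-\theta}a(\mathrm dr)\Big\|_p.
\]
Split this integral dyadically in $t+h-r$ and use \eqref{eq:mom1}.
\end{proof}

Suppose that a regular solution satisfies \eqref{eq:pot} for all $s\ge0$, and fix $s>0$. Lemma~\ref{lem:second} gives $X_s\in\cH^{1-\alpha}$ a.s. Our hypotheses are preserved by time shifts and by conditioning on events of $\F_s$. So Proposition~\ref{prop:improve} applies on $[s,T]$, conditionally on $\F_s$, with $\rho=C|X_s|_{1-\alpha}^2$. We call this \emph{restarting at $s$}.

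\subsection{Equivalence of (a), (b) and (c)}
Let $X$ be a regular solution started from $\mu\in\cH$.

\step1 The second half of (b) says that $B_{0,\infty}(f)=0$ for $f\in\Cc(\R^2\times(0,\infty))$. We claim that it implies
\begin{equation}\label{eq:froms}
A(g\one_{(s,\infty)})=\cE_s(Rg)+2\int_s^\infty\!\!\int\Phi_r(Rg)\dd M,\qquad s>0,\ g\in\cT.
\end{equation}
Spatial cutoffs and dominated convergence in \eqref{eq:B} give $B_{0,\infty}(f)=0$ for all $f\in\cT$ that vanish near $t=0$. Now let $f\in\cT$ and $\chi\in\Cc(0,\infty)$. Fubini's theorem for $B^\vep$ and the uniform convergence give
\[
\int\chi'(s)B_{s,\infty}(f)\dd s=B_{0,\infty}(\chi f)=0.
\]
The continuous function $s\mapsto B_{s,\infty}(f)$ is therefore constant. It vanishes for large $s$, hence everywhere. Taking $f=Rg$ gives \eqref{eq:froms}.

\step2 \emph{(a) implies (b).} For $f\in\Cc(\R^2\times(0,\infty))$, compare \eqref{eq:B} at $s=0$ with \eqref{eq:chen} for $g=\fL f$. This gives $B_{0,\infty}(f)=0$. Subtracting \eqref{eq:froms} from \eqref{eq:chen} shows that $\cE_t(Rg)+A(g\one_{[0,t]})$ is a continuous local martingale. For $g\ge0$ it is nonnegative, hence a supermartingale. So \eqref{eq:pot} holds for $s=0$. Lemma~\ref{lem:second} then gives $X_t\to\mu$ in $L^2(\PP;\cH)$.

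\step3 \emph{(b) implies (c).} Let $0\le g\in\cT$ and $s>0$. By \eqref{eq:froms},
\begin{equation}\label{eq:loc}
t\longmapsto\cE_t(Rg)+A(g\one_{(s,t]}),\qquad t\ge s,
\end{equation}
is a nonnegative continuous local martingale. This gives \eqref{eq:pot} for $s>0$.

For $G\in\F_0$ and $\eta>0$, integrate \eqref{eq:pot} over $G\cap\{\cE_s(Rg)\le\cE_0(Rg)+\eta\}$. The probability of the second event tends to one as $s\to0$. Fatou's lemma gives \eqref{eq:pot} for $s=0$.

Now restart at $s>0$ with $p=2$ and $\alpha=3/4$. By \eqref{eq:mom1}, the supremum of \eqref{eq:loc} is conditionally square-integrable. So \eqref{eq:loc} is a martingale, and \eqref{eq:pot} is an equality. The equality extends to $s=0$, because $X_s\to\mu$ in $L^2(\PP;\cH)$. It\^o's isometry in \eqref{eq:mild} now gives (c).

\step4 \emph{(c) implies (a).} By Lemma~\ref{lem:two}, equality holds in \eqref{eq:pot}. Let $g\in\cT$ and $f=Rg$. Then
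\[
L_t:=\cE_t(f)+A(g\one_{[0,t]})=\E[A(g)\mid\F_t]
\]
is a martingale, and it is continuous on $(0,\infty)$. By \eqref{eq:B}, for $0<s\le t$,
\begin{equation}\label{eq:BL}
B_{s,t}(f)=L_s-L_t+2\int_s^t\!\!\int\Phi_r(f)\dd M.
\end{equation}
So $t\mapsto B_{s,t}(f)$ is a continuous local martingale. We show that its quadratic variation vanishes.

Restart at $s$ with $p=4$ and $\alpha=1/3$, on an event where $|X_s|_{2/3}$ is bounded. Apply \eqref{eq:B} on an interval $(t,t+h]$ with $t\ge s$, and estimate its three terms by \eqref{eq:mom1}.
\begin{itemize}
\item The first term is at most $C\int_0^h\bar e_u\dd u$, whose $L^2$ norm is $O(h^{2/3})$.
\item The integrand of the second is at most $Cw^{1/2}\int_0^hu^{-1/2}\bar e_u^{1/2}\dd u$. This last integral has $L^4$ norm $O(h^{1/3})$. So the second term has $L^2$ norm $O(h^{2/3})$.
\item The third term has $L^2$ norm $O(h^{2/3}\log(e/h))$.
\end{itemize}
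The expected sum of squared increments over a partition of mesh $h$ is thus $O(h^{1/3}\log^2(e/h))$. Hence $B_{s,t}(f)=0$.

As $s\downarrow0$, the martingale $L_s$ converges a.s., and the limit is $\cE_0(f)$ by Lemma~\ref{lem:second}. So $L$ is a continuous martingale on $[0,\infty)$. By \eqref{eq:BL} its bracket is $4\int\Phi(f)^2\dd A$, which is therefore finite. Letting $s\to0$ and $t\to\infty$ in \eqref{eq:BL} gives (a).

Lastly, let $g_n\to g$ pointwise with $|g_n|\le Cw\one_{[0,T]}$. Then $\E|A(g_n-g)|\to0$, so the martingales $L$ converge uniformly in probability. By Lemma~\ref{lem:path}, the stochastic integrals converge on each $[s,T]$ with $s>0$. The monotone class theorem extends \eqref{eq:chen} to Borel $g$.

\section{Existence and uniqueness in law}\label{sec:law}
\subsection{The flow started from $H^{-1}$}
We recall from \cite[Definition 1.2, Theorem 1.3 and Proposition 1.5]{T} that $Z$ exists and that its law is determined by the following properties.
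\begin{itemize}
\item[(Z1)] $Z_{s,t}$ is a vaguely continuous family of nonnegative measures on $\R^2\times\R^2$. It is independent over non-overlapping time intervals.
\item[(Z2)] For $r<s<t$ there are continuous $0\le m_j\in L^2$, whose convolution operators converge strongly to the identity on $L^2$, such that $\iint_{y,y'}Z_{r,s}(\mathrm dx,\mathrm dy)m_j(y-y')Z_{s,t}(\mathrm dy',\mathrm dz)\to Z_{r,t}$ vaguely in probability.
\item[(Z3)] For $n\le4$, the $n$th moment measure of $Z_{s,t}$ is the kernel of the $n$-body delta-Bose semigroup at time $t-s$. This is a bounded self-adjoint operator on $L^2(\R^{2n})$ \cite{GQT}. In particular, $\E Z_{s,t}(\mu,\phi)=\la\mu,P_{t-s}\phi\ra$ and $\E Z_{s,t}(\mu,\phi)^2=q_{t-s}(\mu,\phi)$.
\end{itemize}
Time shifts and time reversal preserve these properties. Hence $Z$ is stationary, and
\begin{equation}\label{eq:rev}
Z_{0,t}(\mu,\phi)\overset{d}{=}Z_{0,t}(\phi,\mu).
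\end{equation}
For bounded $\mu\ge0$, the process $Z_{0,t}(\mu,\cdot)$ is the limit studied in \cite{C}. By \cite[Theorem 2.7 (2$^\circ$)]{C}, uniformly over unit squares $S$ and intervals $I\subset[0,T]$,
\begin{equation}\label{eq:four}
\E[A(S\times I)^2]\le C|I|^{3/2}.
\end{equation}

\begin{prop}\label{prop:exist}
The map $\mu\mapsto X^\mu$ extends linearly to $\cH$, with $\E|X^\mu_t|_0^2\le C|\mu|_0^2$ for $t\le T$. Each $X^\mu$ is a regular solution satisfying {\rm(c)}. If $\mu\in\cH^{1-\alpha}$, then \eqref{eq:mom1} and \eqref{eq:mom2} hold with $\rho=|\mu|_{1-\alpha}^2$. For $\phi\in\Cc$, the function $u_t(\mu)=\E\exp(iX^\mu_t(\phi))$ is Lipschitz on $\cH$, and
\begin{equation}\label{eq:semi}
u_{t+h}(\mu)=\E u_t(X^\mu_h).
\end{equation}
\end{prop}
\begin{proof}
\step1 Let $\mu\in\Cc$, and use the filtration of $Z$. By (Z3), $X^\mu_s\in\cH$ a.s.\ for every weight. Put $\mu_j(y')=\int X^\mu_s(\mathrm dy)m_j(y-y')$, which lies in $L^2$. Convolution commutes with Bessel potentials, so $\mu_j\to X^\mu_s$ in the unweighted space $H^{-1}$.

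By (Z2), $Z_{s,t}(\mu_j,\phi)\to X^\mu_t(\phi)$ in probability. This sequence is bounded in $L^4$, by (Z3), independence and the uniform boundedness of the convolution operators. So we may pass to the limit in its first two conditional moments given $\F_s$. This proves (c), and Lemma~\ref{lem:two} shows that $X^\mu$ is a solution.

\step2 Suppose also that $\mu\ge0$. Since $\cK_t\mu\le Ce^{-c|x|^2}$, we have $\E A(S\times I)\le C|I|e^{-c\,{\rm dist}(0,S)^2}$. Interpolate with \eqref{eq:four} and sum over $S$. For every weight, this gives $\|a(I)\|_{3/2}\le C|I|^{5/6}$. By Kolmogorov's criterion, $a$ is H\"older on $[0,T]$. The same holds for signed $\mu$, because $A^{\mu_1-\mu_2}\le2A^{\mu_1}+2A^{\mu_2}$. Thus Proposition~\ref{prop:improve} applies to all $\mu\in\Cc$.

\step3 Let $\mu_n\in\Cc$ converge to $\mu$ in $\cH$. By linearity and Lemma~\ref{lem:second}, $X^{\mu_n}_t$ converges in $L^2(\PP;\cH)$. By Doob's inequality, $X^{\mu_n}(\phi)$ converges locally uniformly in probability. The limit $X^\mu$ satisfies (c), so it is a solution. Moreover $a^{\mu_n}(I)\to a^\mu(I)$ in $L^1$.

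If $\mu\in\cH^{1-\alpha}$, choose the $\mu_n$ to converge in that space. Fatou's lemma then gives \eqref{eq:mom1} and \eqref{eq:mom2}. For general $\mu$, restart $X^{\mu_n}$ at $s>0$ with $p=4$ and $\alpha=1/3$. Kolmogorov's criterion and Lemma~\ref{lem:second} bound the expected $(1/3)$-H\"older norm of $a^{\mu_n}$ on $[s,T]$ by $C(s)|\mu_n|_0^2$. By Fatou's lemma, $X^\mu$ is regular.

\step4 The second-moment bound makes $u_t$ Lipschitz. By the first-moment formula, $X^\mu_t=Z_{0,t}(\mu,\cdot)$ for every $\mu\in L^2(w\dd x)$. In the setting of Step 1, it follows that
\[
\E[\exp(iZ_{s,t}(\mu_j,\phi))\mid\F_s]=u_{t-s}(\mu_j).
\]
Letting $j\to\infty$ proves \eqref{eq:semi} for $\mu\in\Cc$. It extends to $\cH$ by continuity.
\end{proof}

\subsection{End of the proof of Theorem~\ref{thm:main}}
The process $X^\mu$ satisfies (c), hence (a) and (b). Condition (b) depends only on the law of $X$, so (d) implies (b). It remains to prove that (c) implies (d).

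\step1 Fix $\phi\in\Cc$ and $T>0$. For $r\le T$, the map $\Psi\eta=X^\eta_r(\phi)$ is linear and bounded from $\cH$ to $L^2(\PP)$. By BDG and Proposition~\ref{prop:exist} with $p=2$ and $\alpha=9/10$, we have $\|\Psi\eta\|_4\le C|\eta|_{1/10}$. Taylor's formula gives
\begin{equation}\label{eq:taylor}
\Big|u_r(\zeta+\eta)-u_r(\zeta)-\E\Big[e^{i\Psi\zeta}\Big(i\Psi\eta-\tfrac12(\Psi\eta)^2\Big)\Big]\Big|\le C|\eta|_{1/10}^3,
\end{equation}
uniformly in $\zeta\in\cH$. The expectation is the sum of a bounded linear form and a bounded quadratic form in $\eta\in\cH$.

\step2 Let $X$ be a regular solution satisfying (c), and let $0<s\le t<t+h\le T$. Condition on an event of $\F_s$ on which $|X_s|_{5/6}$ is bounded. Let $\tilde X$ be the SHF started from $X_t$ and driven by an independent flow. Put
\[
\eta=X_{t+h}-P_hX_t,\qquad\tilde\eta=\tilde X_h-P_hX_t.
\]
Restart at $s$ with $p=7$ and $\alpha=1/6$. Since $1/6+4/5<1$, we obtain
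\[
\big\||\eta|_{1/10}^2\big\|_7\le Ch^{7/10},\qquad\big\||X_t|_{4/5}^2\big\|_7\le C.
\]
Proposition~\ref{prop:exist} with $p=7$ and $\alpha=1/5$ then gives $\||\tilde\eta|_{1/10}^2\|_7\le Ch^{7/10}$.

By (c), given $\F_t$, both $\eta$ and $\tilde\eta$ have mean zero and the same covariance operator on $\cH$. Apply \eqref{eq:taylor} to each of them, with $\zeta=P_hX_t$ and $r=T-t-h$. The linear and quadratic terms have equal expectations. Using \eqref{eq:semi}, we find
\[
\big|\E u_{T-t-h}(X_{t+h})-\E u_{T-t}(X_t)\big|\le Ch^{21/20}.
\]

\step3 Sum over a partition of $[s,T]$ and let $h\to0$. Since the conditioning event was arbitrary,
\[
\E[e^{iX_T(\phi)}\mid\F_s]=u_{T-s}(X_s).
\]
This extends to $s=0$, because $X_s\to\mu$ in $\cH$ in probability. Characteristic functionals determine laws on $\cH$. So $X$ is Markov, with the same transition kernel and initial state as $X^\mu$. This proves (d). \qed

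\begin{proof}[Proof of Corollary~\ref{cor:levy}]
(1$^\circ$) Taking $\phi=p_u(x-\cdot)$ in (c) shows that $X_t\in\cH$ a.s. By Lemma~\ref{lem:two}, $X$ is a solution. Replace the weight by $w=e^{-\la x\ra}$, so that $\phi=w^{1/2}$ is a Schwartz function. Then $M(\phi)$ is locally H\"older on $(0,\infty)$, and it is a Brownian motion run with the clock $a$.

The probability that Brownian motion oscillates by less than $4\delta$ during a time $\delta$ is at most $e^{-c/\delta}$ for small $\delta$. By the Borel--Cantelli lemma over dyadic intervals, on a bounded range it oscillates by at least $\delta$ on every interval of small length $\delta$. Hence $a(I)$ is at most the oscillation of $M(\phi)$ on $I$, for all short $I\subset[s,T]$. So $X$ is regular, and Theorem~\ref{thm:main} applies.

(2$^\circ$) Suppose that the law $\PP$ of $X^\mu$ is a proper convex combination of laws $\PP_1,\PP_2$ under which all $M(\phi)$ are local martingales. Since $\PP_i\ll\PP$, the brackets, regularity and (b) all pass to $\PP_i$. Thus $\PP_i=\PP$. By the Jacod--Yor theorem \cite[Theorem 11.2]{J}, this extremality is equivalent to the representation property.
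\end{proof}

\section{The covariation measure at fixed times}\label{sec:fixed}
We prove Theorem~\ref{thm:fixed}. Take $w=e^{-\la x\ra}$ and write $\|\psi\|_w=\sup|\psi|/w$. We allow any smooth $\phi$ whose derivatives of all orders, including zero, are $O(w)$. Below, $\delta>0$ is arbitrarily small and $p$ is arbitrarily large. Since $\mu\in\cH^\theta$ for all $\theta<1$, Proposition~\ref{prop:exist} gives $\|a(I)\|_p\le C|I|^{1-\delta}$.

\step1 We claim that the following variable has all moments:
\[
\Xi=\sup\big\{u^\delta w(x)^{1/4}|P_uX_t(x)|:x\in\R^2,\ t\le T,\ 0<u\le T+1\big\}.
\]
Let $\psi=p_u(x-\cdot)$. By \eqref{eq:rev}, $P_uX_t(x)$ has the law of
\[
X^\psi_t(\mu)=\la\psi,P_t\mu\ra+\int_0^t\!\!\int P_{t-r}\mu\dd M^\psi.
\]
For the weight $1$ we have $|\psi|_\delta^2\le Cu^{-\delta}$. So Proposition~\ref{prop:exist} and BDG give $\|P_uX_t(x)\|_p\le Cu^{-\delta/2}$.

Now let $u=2^{-n}$ and let $v$ be a multiple of $u$. By Doob's inequality, the same bound holds for $\sup_{t\le v-u}|P_{v-t}X_t(y)|$. Given $t\le T$ and $u'\in[3u,6u]$, choose $v$ with $v-t\in[u,2u]$. Jensen's inequality gives
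\[
w(x)|P_{u'}X_t(x)|^p\le Cu^{-1}\int w(y)|P_{v-t}X_t(y)|^p\dd y.
\]
There are $O(1/u)$ values of $v$. So the supremum of the left side has expectation $O(u^{-2-\delta p/2})$. Summing over $n$ with $p$ large proves the claim.

\step2 For $0\le t\le T$ and $t\le v\le T+1$, put
\[
N^\psi(t,v)=2\int_0^t\!\!\int P_{v-r}(\psi P_{v-r}X_r)\dd M.
\]
The function $F_u=P_u(\psi P_uX_r)$ satisfies $|F_u|+u|\partial_uF_u|\le C\Xi\|\psi\|_wu^{-\delta}w^{1/2}$. Increase $v$, or else $t$, by $h$. The bracket of the increment of $N^\psi$ is at most $C\Xi^2\|\psi\|_w^2$ times, respectively,
\[
\int_0^t(v-r)^{-2\delta}\min\Big(1,\frac h{v-r}\Big)^2a(\mathrm dr)\qquad\text{or}\qquad\int_t^{t+h}(t+h-r)^{-2\delta}a(\mathrm dr).
\]
By dyadic splitting, both have $L^p$ norm $O(h^{1-3\delta})$. Thus, for every $\kappa<1/2$,
\begin{equation}\label{eq:N}
\|N^\psi(t,v)-N^\psi(t',v')\|_p\le C\|\psi\|_w(|t-t'|+|v-v'|)^\kappa.
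\end{equation}

\step3 Define
\[
U_t(\psi)=\la\psi,(P_t\mu)^2\ra+N^\psi(t,t),\qquad\nu_t(\psi)=\int_0^t\s(v)U_{t-v}(P_{v/2}\psi)\dd v.
\]
By the stochastic Fubini theorem, \eqref{eq:chen} reads $A(g)=\int U_t((Rg)_t)\dd t$. For $g=\chi(t)\phi(x)$ this is $A(g)=\int\chi(t)\nu_t(\phi)\dd t$.

Since $\s$ is locally integrable, $\|\nu_t(\psi)\|_p\le C\|\psi\|_w$ for $t\le T$. Moreover,
\begin{equation}\label{eq:nu}
\|\nu_t(\psi)-\nu_{t'}(\psi)\|_p\le C(s)\|\psi\|_w|t-t'|^\kappa,\qquad t,t'\in[s,T].
\end{equation}
For the stochastic part this follows from \eqref{eq:N}, on setting $N^\psi(t,t)=0$ for $t<0$. For the deterministic part, use $|\partial_r\la\psi,(P_r\mu)^2\ra|\le C\|\psi\|_w/r$ and the boundedness of $\s$ away from zero.

Kolmogorov's criterion gives a continuous version of $\nu_t(\phi)$. For $\phi\ge0$ it is nonnegative, being a density of a positive measure. Riesz's theorem on a countable dense family gives the measures $\nu_t$ and proves (1$^\circ$).

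\step4 Let $D^\vep_t=\la\phi,(P_\vep X_t)^2\ra-\ell_\vep\nu_t(\phi)$. By \eqref{eq:ito},
\begin{align*}
D^\vep_t={}&\la\phi,(P_{t+\vep}\mu)^2\ra+N^\phi(t,t+\vep)-\ell_{t+\vep}\nu_t(\phi)\\
&+\int_0^t\frac{\nu_{t-v}(P_{(v+\vep)/2}\phi)-\nu_t(\phi)}{4\pi(v+\vep)}\dd v.
\end{align*}
Let $t\in[s,T]$. At $\vep=0$ the numerator is $O(v^\kappa)$ in $L^p$, by \eqref{eq:nu}. It differs from its value at $\vep$ by $O(\vep)$. So the right side has a limit $D_t$ as $\vep\to0$. By \eqref{eq:N},
\[
\|D^\vep_t-D_t\|_p\le C\vep^\kappa+C\int_0^T\frac{\vep+\vep v^{\kappa-1}}{v+\vep}\dd v\le C\vep^\kappa.
\]
In particular, $D$ is continuous in $L^p$. For $\chi\in\Cc(0,\infty)$ we have $\int\chi D_t\dd t=B_{0,\infty}(\chi\phi)=0$. Hence $D=0$, and $\|D^\vep_t\|_p\le C\vep^\kappa$.

On $[2^{-n-1},2^{-n}]\times[s,T]$, the formula for $D^\vep_t$ shows that it is $\kappa$-H\"older in $(\vep,t)$ in $L^p$, with constant $C2^n$. Interpolate the two bounds, with a small weight $\eta$ on the H\"older one, and apply Kolmogorov's criterion with $p>2/(\eta\kappa)$. The supremum of $|D^\vep_t|$ over this rectangle then has $L^p$ norm $O(2^{-n(\kappa-2\eta)})$. The Borel--Cantelli lemma gives (2$^\circ$).

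\step5 Let $0\le\phi\in\Cc(D)$ be nonzero, and put $S_\vep=\la\phi,(P_\vep X_t)^2\ra$. By \cite[Corollary 1.3]{CT}, $Z_{0,t}(\mu,\phi)>0$ a.s.\ whenever $\mu,\phi\ge0$ are not a.e.\ zero. If $\nu_t(\phi)=0$, then $S_\vep\to0$ by (2$^\circ$), which forces $X_t(\phi)=0$. So $\nu_t(\phi)>0$ a.s., and
\[
\nu_t(\phi)=\lim_{\vep\to0}\frac{4\pi S_\vep}{\log\vep^{-1}},\qquad
\log\beta=\lim_{\vep\to0}\Big(\log\vep^{-1}-\gamma-\frac{4\pi S_\vep}{\nu_t(\phi)}\Big).
\]
Replacing $X_t$ by $X_t|_D$ changes $S_\vep$ by $O(e^{-c/\vep})$. Thus one measurable function of $X_t|_D$ equals $\beta$ a.s., for every $\beta$. This proves (3$^\circ$). \qed

\section{An irregular solution}\label{sec:counter}
We prove Theorem~\ref{thm:counter}. The noise is switched off until an exponential time. The missing variance is then restored by a perturbation that tends to zero as a distribution, but whose $H^{-1}$ norm does not.

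\step1 Fix $r\ge0$ and put $\mu_r=P_r\mu$. Let $\xi$ be a white noise on $\R^2$, independent of $Z$. Let $W^\vep$ be the SHF started from
\[
W_0^\vep=\mu_r+\ell_\vep^{-1/2}P_\vep(\mu_r\xi).
\]
For every weight, $\E|W^\vep_0|_0^2$ is bounded as $\vep\to0$. By Lemma~\ref{lem:second}, so is $\E|W^\vep_t|_{1/2}^2$ for each $t>0$. Using the weight $w\la x\ra$ and Rellich's theorem, we see that $W^\vep_t$ is tight in $\cH$.

By \eqref{eq:rev}, with $G$ an independent standard normal variable,
\[
W^\vep_t(\phi)\overset d=X^\phi_t(\mu_r)+\big(\ell_\vep^{-1}\la\mu_r^2,(P_\vep X^\phi_t)^2\ra\big)^{1/2}G.
\]
By Section~\ref{sec:fixed}, the right side converges in every $L^p$ to $X^\phi_t(\mu_r)+\nu^\phi_t(\mu_r^2)^{1/2}G$. Here $\nu^\phi$ is the density belonging to $X^\phi$, and $\E\nu_t^\phi=\cK_t\phi$. So the law of $W^\vep_t$ converges to a law on $\cH$, which is Borel in $r$.

The transition kernel of the SHF is weakly continuous on $\cH$ by Proposition~\ref{prop:exist}. Hence these limits form an entrance law. They define a process $(W_t)_{t>0}$ that evolves as the SHF and satisfies
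\begin{equation}\label{eq:W}
\E W_t(\phi)=\mu_r(P_t\phi),\qquad\E W_t(\phi)^2=q_t(\mu_r,\phi)+\la\mu_r^2,\cK_t\phi\ra.
\end{equation}
The process $W_t(\phi)-\frac12\int_0^tW_v(\Delta\phi)\dd v$ is an $L^2$-bounded martingale on $(0,1]$. So $W_t(\phi)$ converges a.s.\ as $t\downarrow0$. Its variance is $O(\int_0^t\s)$ by \eqref{eq:W}, so the limit is $\mu_r(\phi)$.

\step2 Let $\tau$ be exponential with mean one. Put $X_t=P_t\mu$ for $t\le\tau$. Given $\tau=r$, put $X_t=W_{t-r}$ for $t>r$. Each $X(\phi)$ is continuous. Use the filtration generated by $X_t$ and $\one_{\{\tau\le t\}}$.

On $\{\tau<s\}$, (c) holds by the Markov property of $W$. On $\{\tau>s\}$, its first identity follows from \eqref{eq:W}. For the second, the symmetry of $q$ gives
\[
F(r):=q_{t-r}(\mu_r,\phi)=\mu(P_t\phi)^2+\int_r^t\la\mu_v^2,\cK_{t-v}\phi\ra\dd v.
\]
By \eqref{eq:W}, on $\{\tau>s\}$,
\[
\E[X_t(\phi)^2\mid\F_s]=e^{-(t-s)}F(t)+\int_s^te^{-(r-s)}\big(F(r)-F'(r)\big)\dd r=F(s)=q_{t-s}(X_s,\phi).
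\]
So (c) holds, and $X$ is a solution by Lemma~\ref{lem:two}. On the event $\{\tau>1\}$, $A$ vanishes up to time one while $X$ does not. Thus (b) fails, and $X$ does not have the law of $X^\mu$. \qed

\section{Heat kernel and integral bounds}\label{sec:heat}
\begin{lem}\label{lem:heat}
Let $T<\infty$ and $0<u,v\le T$.

{\rm(1$^\circ$)} $P_uw\le Cw$ and $e_{v+u}(\mu)\le Ce_v(\mu)$. There is $u_w\in(0,1)$ such that both hold with $C=2$ for $u\le u_w$. Also $e_u(\mu)\le Cu^{\theta-1}|\mu|_\theta^2$.

{\rm(2$^\circ$)} If $|f|\le w$, then $|P_u(fP_u\mu)|\le Cw^{1/2}u^{-1/2}e_u(\mu)^{1/2}$. For $0<\theta<1$, $|p_v(\cdot-y)|_\theta^2\le Cv^{-\theta}w(y)$.

{\rm(3$^\circ$)} $\int_0^h\s\le8\pi e/\log(1/h)$ for all $h$ small in terms of $\beta$. The convolution of $\s(t)$ with $\log(1+1/t)$ is bounded on $(0,T]$.

{\rm(4$^\circ$)} $R$ and $\fL$ map $\cT$ to itself and are mutually inverse.
\end{lem}
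\begin{proof}
(1$^\circ$) The first bound follows from $w(x)\le e^{C|x-y|}w(y)$. The second follows from it and $(P_{v+u}\mu)^2\le P_u[(P_v\mu)^2]$. For the last, average the second over a dyadic range of $v$.

(2$^\circ$) We have $\la w,p_u(\cdot-y)^2\ra=P_{u/2}w(y)/(4\pi u)\le Cw(y)/u$. The first bound is now Cauchy--Schwarz. The second follows from $\int_0^1u^{-\theta}(u+v)^{-1}\dd u\le Cv^{-\theta}$.

(3$^\circ$) For $\lambda>\beta$,
\begin{equation}\label{eq:lap}
\int_0^\infty e^{-\lambda t}\s(t)\dd t=4\pi\int_0^\infty(\beta/\lambda)^u\dd u=\frac{4\pi}{\log(\lambda/\beta)}.
\end{equation}
Taking $\lambda=1/h$ gives the first bound. For the second, split the convolution at its midpoint. Use the first bound on one half. On the other, use $\s(t)\le C/(t\log^2(t\wedge\frac12))$, which is stated in \cite[Remark 5.3]{C}.

(4$^\circ$) Both operators commute with derivatives, and $|P_{u/2}f_{t+u}-f_t|\le Cuw$ for $f\in\cT$. So both preserve $\cT$. Each acts by pairing the function $u\mapsto P_{u/2}f_{t+u}(x)$ with a distribution supported on $[0,\infty)$. Composition of such operators corresponds to convolution of the distributions.

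For $R$ the distribution is $\s$. For $\fL$ it is the limit of $\ell_\vep\delta_0-\mathrm du/(4\pi(u+\vep))$ as $\vep\to0$. Since
\[
\int_0^\infty\frac{e^{-\lambda u}}{u+\vep}\dd u=-\log(\lambda\vep)-\gamma+o(1),
\]
its Laplace transform is $\log(\lambda/\beta)/(4\pi)$. By \eqref{eq:lap}, the convolution of the two distributions is $\delta_0$.
\end{proof}

\end{document}
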